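\documentclass{amsart}
\usepackage[a4paper,tmargin=40mm,bmargin=35mm,hmargin=30mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{tikz-cd}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\arabic*),font=\normalfont}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fmod}{mod}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Prod}{Prod}
\DeclareMathOperator{\Hom}{Hom}
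\DeclareMathOperator{\RHom}{\mathbf{R}Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\HH}{HH}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Lo}{\otimes_A^{\mathbf L}}
\newcommand{\Ae}{A^{\mathrm e}}
\newcommand{\bd}{\mathrm{b}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title[Tilting complexes and nilpotent ideals]{Tilting complexes and nilpotent ideals over Calabi--Yau algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every bounded t-structure in the perfect derived category of a Calabi--Yau algebra comes from a cotilting object, so that its heart is derived equivalent to the algebra. The proof applies the cyclic symmetry of Hochschild homology to a filtration of the diagonal bimodule. The same method shows that a connective twisted Calabi--Yau dg algebra whose total cohomology is a noetherian module over its degree zero part is concentrated in degree zero, and is a finite product of prime rings. In particular, every noetherian Artin--Schelter regular algebra is a domain. All results hold over an arbitrary field.
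\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A derived category usually carries many t-structures, and only some of their hearts have the same derived category again. Tilting theory singles these out. Rickard \cite{Ric89} treated the hearts that are module categories, and Psaroudakis and Vit\'oria \cite{PsV18} extended his theorem to large objects. In their theory, a bounded silting or cosilting object induces a derived equivalence exactly when it is tilting or cotilting. The latter property asks for the vanishing of negative self-extensions, which is difficult to verify in practice.

For a commutative noetherian ring $R$, much is known about this problem. Hrbek, Nakamura, and \v{S}\v{t}ov\'{\i}\v{c}ek \cite{HNS24} built silting and cosilting objects from local cohomology. They proved that those attached to a codimension function are tilting and cotilting if $R$ has a dualizing complex. They also found that the tilting property restricts the ring, for instance by forcing it to be universally catenary; see \cite{HM23} for further results of this kind. Pavon and Vit\'oria \cite[\S 6]{PaV21} proved that every intermediate compactly generated t-structure which restricts to $\D^\bd(\fmod R)$ is cotilting. All of this work depends on the classification of t-structures in terms of $\Spec R$.

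Over noncommutative rings there is no such classification in general, and the theorem of Pavon and Vit\'oria already fails for triangular $2\times2$ matrices. This leads to the following question:
\begin{center}\emph{Over which rings does every bounded t-structure induce a derived equivalence?}\end{center}
Stanley and van Roosmalen \cite{SvR16} showed that, for finite-dimensional hereditary algebras, the Serre functor decides whether a given t-structure does so. Li, Pertusi, and Zhao \cite{LPZ22} obtained derived equivalences for certain hearts of homological dimension two. Our first main result treats all Calabi--Yau algebras, in every dimension, and puts no condition on the bounded t-structure.

\begin{theorem}[Theorem \ref{main-cotilt}]\label{intro-cotilt}
Let $A$ be a Calabi--Yau algebra, or more generally a connective Calabi--Yau dg algebra. Then every bounded t-structure in $\per A$ is the restriction of a cotilting t-structure in $\D(A)$. If $\cH$ is its heart, the realization functor
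\[\D^\bd(\cH)\to \per A\]
is a triangulated equivalence.
\end{theorem}

If the algebra $A$ is right noetherian, then $\per A=\D^\bd(\fmod A)$. Examples are the Weyl algebras, the enveloping algebras of unimodular Lie algebras, and the three-dimensional Sklyanin algebras. The theorem extends to twisted Calabi--Yau algebras when the coaisle is preserved by the Nakayama functor. This proviso cannot be omitted (Example \ref{cycle}).

For a compact silting object, the obstruction to being tilting is the negative cohomology of its dg endomorphism algebra. When this cohomology is bounded, it is a nilpotent ideal of the graded endomorphism ring. It is then natural to ask:
\begin{center}\emph{Does the Calabi--Yau property also exclude nilpotent ideals in degree zero?}\end{center}
Our second main result excludes both kinds of nilpotent ideal.

\begin{theorem}[Theorems \ref{discrete} and \ref{prime}]\label{intro-prime}
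Let $A$ be a connective twisted Calabi--Yau dg algebra such that $\bigoplus_i H^i(A)$ is a noetherian right $H^0(A)$-module. Then the following hold:
\begin{enumerate}
\item $H^i(A)=0$ for all $i\neq 0$.
\item $H^0(A)$ is a finite direct product of prime rings.
\end{enumerate}
In particular, every right noetherian twisted Calabi--Yau algebra is a finite direct product of prime rings.
\end{theorem}

Part (1) is a noncommutative counterpart of a consequence of J{\o}rgensen's amplitude inequality \cite{Jor10}. It shows that, over a Calabi--Yau algebra, a compact silting object satisfying the same finiteness condition is tilting (Corollary \ref{silt-tilt}). Decompositions as in (2) were known for homologically homogeneous rings that are integral over their centers or satisfy a polynomial identity \cite{BH84,SZ94}. We also prove that a prime noetherian Calabi--Yau algebra is a maximal order (Theorem \ref{max-order}).

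The connected graded twisted Calabi--Yau algebras are the regular algebras of Artin and Schelter \cite{AS87}, without the growth condition. It has long been conjectured that the noetherian ones are domains; see the survey \cite{Rog23}. This was proved by Artin, Tate, and Van den Bergh \cite{ATV91} in dimension at most four, by Levasseur \cite{Lev92} under the Auslander condition, and by Stafford and Zhang \cite{SZ94} for PI algebras. We know of no published proof of the general case. It follows quickly from Theorem \ref{intro-prime}.

\begin{theorem}[Theorem \ref{domain}]\label{intro-domain}
Every right noetherian Artin--Schelter regular algebra is a domain.
\end{theorem}

All three theorems come from a single isomorphism (Proposition \ref{duality}). For a Calabi--Yau algebra it reads
\[\Hom_{\D(\Ae)}(A,\RHom_A(K,A)\Lo L)\cong\Hom_{\D(\Ae)}(K,L),\]
where $K$ and $L$ are bimodules and $K$ is perfect as a right module. We take for $K$ and $L$ a lower and an upper part of a filtration of the bimodule $A$. On the right-hand side the relevant morphism vanishes for trivial reasons, while its vanishing on the left-hand side is a strong constraint. The filtration is given by a t-structure in Theorem \ref{intro-cotilt} and by an ideal in Theorem \ref{intro-prime}(2).

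The isomorphism itself combines Van den Bergh duality \cite{VdB98} with the cyclic symmetry of Hochschild homology. It is a form of the familiar agreement of left and right adjoints in the Calabi--Yau setting; compare \cite{CW10}. Our use of it is related to Lenzing's argument \cite{Len69} that nilpotent endomorphisms have trace zero over noetherian rings of finite global dimension.

Section \ref{prelim} collects what we need on t-structures and Calabi--Yau algebras. The duality isomorphism is established in Section \ref{sec-duality} and used in Section \ref{sec-proof} to prove Theorem \ref{intro-cotilt}. Section \ref{sec-ideals} contains the proof of Theorem \ref{intro-prime}. In Section \ref{sec-AS} we deduce Theorem \ref{intro-domain} and state the questions that our method leaves open.

\section{Preliminaries}\label{prelim}

\noindent{\bf Convention.} We work over a field $k$, and $\otimes$ means $\otimes_k$. Dg algebras are graded cohomologically. A dg algebra $A$ is \emph{connective} if $H^i(A)=0$ for $i>0$, and an \emph{algebra} is a dg algebra concentrated in degree zero. Modules are right modules unless stated otherwise, and $\Hom_A$ always refers to right module structures.

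We write $\D(A)$ for the derived category, $\Sigma$ for its suspension, and $\per A$ for its subcategory of compact objects. The derived category of bimodules is $\D(\Ae)$, where $\Ae=A^\op\otimes A$. The right module underlying a bimodule $M$ is denoted by $M_A$. The subcategories $\D^{\le a}(A)$ and $\D^{\ge a}(A)$ are defined by the vanishing of cohomology. If $A$ is connective, then $\D^{\le0}(A)$ is the closure of $A$ under coproducts, extensions, and $\Sigma$.

\subsection{Bounded t-structures and cosilting objects}\label{t-str}
We write a t-structure \cite{BBD82} as a pair $(\cU,\cV)$ with $\Hom(\cU,\cV)=0$ and $\Sigma\cU\subseteq\cU$, and we put
\[\cU^{\le a}:=\Sigma^{-a}\cU,\qquad \cV^{\ge a}:=\Sigma^{1-a}\cV.\]
Its heart is $\cU^{\le0}\cap\cV^{\ge0}$. It is \emph{bounded} if each object lies in $\cU^{\le c}\cap\cV^{\ge -c}$ for some $c$.

Let $A$ be a dg algebra and $(\cX,\cY)$ a bounded t-structure in $\per A$ with heart $\cH$. Its \emph{lift} is the t-structure $(\cU,\cV)$ in $\D(A)$ generated by $\cX$. Thus $\cU$ is the closure of $\cX$ under coproducts, extensions, and $\Sigma$, and $\cV$ is the right orthogonal of $\cX$; see \cite[Theorem A.1]{AJS03}. We use the following facts from \cite[Lemma C.2.4.3]{Lur18} and \cite[Proposition 2.13]{AGH19}. The lift restricts to $(\cX,\cY)$. Its heart $\cG$ is a Grothendieck category, namely the ind-completion of $\cH$. The cohomological functor $H^0_\cG\colon\D(A)\to\cG$ preserves coproducts. Finally, filtered colimits in $\cG$ are homotopy colimits in $\D(A)$, so they are preserved by $\Hom_{\D(A)}(X,-)$ for every $X\in\per A$.

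For each injective object $E\in\cG$, Brown representability provides $C_E\in\D(A)$ with
\begin{equation}\label{CE}
\Hom_{\D(A)}(-,C_E)\cong\Hom_\cG(H^0_\cG(-),E).
\end{equation}
It follows that $C_E\in\cV^{\ge0}$ and $H^0_\cG(C_E)\cong E$.

Suppose that the lift is non-degenerate, and let $C:=C_E$ for an injective cogenerator $E$. By \eqref{CE}, an object $X$ lies in $\Sigma\cU$ (resp.\ $\Sigma\cV$) if and only if $\Hom(X,\Sigma^iC)=0$ for all $i\le0$ (resp.\ $i>0$). In other words, $C$ is a \emph{cosilting object} inducing $(\Sigma\cU,\Sigma\cV)$ in the sense of \cite{PsV18}. The class $\Prod(C)$ of direct summands of products of copies of $C$ consists of the objects $C_{E'}$ with $E'$ injective. The object $C$ and its t-structure are called \emph{cotilting} if $\Prod(C)\subseteq\cG$.

The inclusion of $\cH$ extends to a \emph{realization functor} $\D^\bd(\cH)\to\per A$. By \cite[Proposition 3.1.16]{BBD82}, this is an equivalence if and only if every morphism $X\to\Sigma^iY$ with $X,Y\in\cH$ and $i>0$ is annihilated by $\Sigma^if$ for some monomorphism $f\colon Y\to Y'$ in $\cH$. See also \cite[Theorem 3.11]{PsV18}. The next lemma is well known.

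\begin{lemma}\label{efface}
If $C_E\in\cU$ for every injective object $E\in\cG$, then the realization functor $\D^\bd(\cH)\to\per A$ is an equivalence.
\end{lemma}

\begin{proof}
Let $\xi\colon X\to\Sigma^iY$ be as above, and embed $Y$ in an injective object $E\in\cG$. By assumption $C_E\in\cG$, so $C_E\cong E$, and \eqref{CE} gives $\Hom_{\D(A)}(X,\Sigma^iE)=0$. Write $E$ as a filtered colimit of objects $Y_\lambda\in\cH$. Since $X$ and $Y$ are compact, the embedding factors through a morphism $f\colon Y\to Y_\lambda$ with $\Sigma^if\circ\xi=0$. This $f$ is a monomorphism.
\end{proof}

\subsection{Calabi--Yau algebras}
A dg algebra $A$ is \emph{smooth} if $A\in\per\Ae$. We then put $A^!:=\RHom_{\Ae}(A,\Ae)$, regarded as a bimodule in the usual way.

\begin{definition}\label{CY}
A smooth dg algebra $A$ is \emph{Calabi--Yau} of dimension $n$ if $\Sigma^nA^!\cong A$ in $\D(\Ae)$; see \cite{Gin06,Kel11}. A smooth connective dg algebra $A$ is \emph{twisted Calabi--Yau} of dimension $n$ if the bimodule
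\[U:=\Sigma^nA^!\]
is invertible for $\Lo$, and both $U$ and its inverse lie in $\D^{\le0}(\Ae)$. We call $U$ the \emph{Nakayama bimodule}.
\end{definition}

For a twisted Calabi--Yau dg algebra, the equivalences $-\Lo U$ and $U\Lo-$ preserve the standard t-structures. If $A$ is an algebra, $U$ is therefore an ordinary invertible bimodule, and we recover the usual definition. This includes the case where $U$ is $A$ twisted by an automorphism.

\begin{lemma}\label{smooth}
Let $A$ be a smooth connective dg algebra.
\begin{enumerate}
\item There is an integer $m$ such that $\RHom_A(X,Y)\in\D^{\le b-a+m}(k)$ whenever $X\in\D^{\ge a}(A)$ and $Y\in\D^{\le b}(A)$, and likewise for left modules.
\item If $\bigoplus_iH^i(A)$ is a noetherian right $H^0(A)$-module, then $\per A$ consists of the objects whose total cohomology is finitely generated over $H^0(A)$.
\item The lift $(\cU,\cV)$ of a bounded t-structure in $\per A$ satisfies $\D^{\le-c}(A)\subseteq\cU\subseteq\D^{\le c+m}(A)$ for some $c$. In particular, it is non-degenerate.
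\end{enumerate}
\end{lemma}

\begin{proof}
(1): Choose $m$ so that the bimodule $A$ is obtained from the objects $\Sigma^i\Ae$ with $|i|\le m$ by extensions and direct summands. Then $X\cong X\Lo A$ is obtained in the same way from the objects $\Sigma^i(X\otimes A)$. It remains to note that $\RHom_A(X\otimes A,Y)\cong\Hom_k(X,Y)$ lies in $\D^{\le b-a}(k)$.

(2): Compact objects have finitely generated total cohomology. Conversely, let $X\in\D^{\ge a}(A)$ have this property. By repeatedly killing the top cohomology with a shifted free module of finite rank, we obtain for each $b$ a triangle $P\to X\to Y\to\Sigma P$ with $P\in\per A$ and $Y\in\D^{\le b}(A)$. If $b<a-m$, then $X\to Y$ vanishes by (1), so $X$ is a direct summand of $P$.

(3): Let $(\cX,\cY)$ be the t-structure and choose $c$ with $A\in\cX^{\le c}\cap\cY^{\ge-c}$. The first inclusion holds because $\Sigma^cA\in\cX$. If $X\in\cX$, then $\RHom_A(X,A)\in\D^{\ge-c}(A^\op)$. Hence $X\cong\RHom_{A^\op}(\RHom_A(X,A),A)$ lies in $\D^{\le c+m}(A)$ by (1). This gives the second inclusion.
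\end{proof}

\section{A duality for bimodules}\label{sec-duality}

For $K\in\D(\Ae)$, put
\[K^\vee:=\RHom_A(K,A)\in\D(\Ae).\]
Up to signs, the bimodule structure is given by $(a\varphi b)(x)=a\varphi(bx)$. In particular, the right action on $K^\vee$ comes from the left action on $K$. We call $K$ \emph{right perfect} if $K_A\in\per A$. In this case the canonical morphism
\begin{equation}\label{tensor-hom}
M\Lo K^\vee\to\RHom_A(K,M)
\end{equation}
is an isomorphism for every right module or bimodule $M$. The following proposition concerns the tensor product taken in the opposite order.

\begin{proposition}\label{duality}
Let $A$ be a connective twisted Calabi--Yau dg algebra with Nakayama bimodule $U$. For $K,L\in\D(\Ae)$ with $K$ right perfect, there is an isomorphism
\[\Hom_{\D(\Ae)}(A,K^\vee\Lo L)\cong\Hom_{\D(\Ae)}(U\Lo K,L\Lo U)\]
which is natural in $K$ and $L$.
\end{proposition}

\begin{proof}
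Let $n$ be the dimension of $A$, and write $\HH_n(M):=H^{-n}(A\otimes^{\mathbf L}_{\Ae}M)$ for the Hochschild homology of a bimodule $M$. Since $A\in\per\Ae$, biduality gives $\RHom_{\Ae}(A^!,M)\cong A\otimes^{\mathbf L}_{\Ae}M$. Thus there is a natural isomorphism
\begin{equation}\label{VdB}
\Hom_{\D(\Ae)}(U,M)\cong\HH_n(M).
\end{equation}
For any two bimodules $M$ and $N$ there is also a natural isomorphism
\begin{equation}\label{cyclic}
\HH_n(M\Lo N)\cong\HH_n(N\Lo M),
\end{equation}
as both sides are $H^{-n}(M\otimes^{\mathbf L}_{\Ae}N)$. Put $L':=L\Lo U$. Then
\begin{align*}
\Hom_{\D(\Ae)}(A,K^\vee\Lo L)
&\cong\Hom_{\D(\Ae)}(U,K^\vee\Lo L')&&\text{since $U$ is invertible,}\\
&\cong\Hom_{\D(\Ae)}(U,L'\Lo K^\vee)&&\text{by \eqref{VdB} and \eqref{cyclic},}\\
&\cong\Hom_{\D(\Ae)}(U,\RHom_A(K,L'))&&\text{by \eqref{tensor-hom},}\\
&\cong\Hom_{\D(\Ae)}(U\Lo K,L')&&\text{by adjunction.}
\end{align*}
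Each step is natural in $K$ and $L$.
\end{proof}

\begin{remark}
The bimodule $K$ need not be perfect over $\Ae$, nor as a left module. For this reason we never have to assume that $\Ae$ is noetherian.
\end{remark}

\section{Proof of Theorem \ref{intro-cotilt}}\label{sec-proof}

Throughout this section, $A$ is a connective twisted Calabi--Yau dg algebra with Nakayama bimodule $U$. We fix a bounded t-structure $(\cX,\cY)$ in $\per A$ with heart $\cH$, and we denote its lift by $(\cU,\cV)$. Since $\D^{\le0}(A)$ is the closure of $A$ under coproducts, extensions, and $\Sigma$, we have
\begin{equation}\label{right-exact}
M\Lo K\in\cU^{\le a+b}\quad\text{if $M\in\D^{\le a}(A)$, $K\in\D(\Ae)$, and $K_A\in\cU^{\le b}$.}
\end{equation}

We first show that the truncations of the right module $A$ can be formed in the category of bimodules.

\begin{lemma}\label{bimodule-t}
The subcategories
\[\cU_{\mathrm e}:=\{M\in\D(\Ae)\mid M_A\in\cU\},\qquad\cV_{\mathrm e}:=\{M\in\D(\Ae)\mid M_A\in\cV\}\]
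form a t-structure in $\D(\Ae)$.
\end{lemma}

\begin{proof}
Let $(\cU',\cV')$ be the t-structure in $\D(\Ae)$ generated by the compact objects $A\otimes X$ with $X\in\cX$. The functor $A\otimes-$ is left adjoint to $M\mapsto M_A$, so $\cV'=\cV_{\mathrm e}$. As a right module, $A\otimes X$ is isomorphic to $\bigoplus_{i\ge0}H^{-i}(A)\otimes\Sigma^iX$, which lies in $\cU$. Therefore $\cU'\subseteq\cU_{\mathrm e}$.

Conversely, let $M\in\cU_{\mathrm e}$ and take a triangle $M'\to M\to M''\to\Sigma M'$ with $M'\in\cU'$ and $M''\in\cV'$. Then $M''_A\in\cU\cap\cV=0$, so $M\cong M'$.
\end{proof}

Let $\tau^{\le a}$ be the truncation functors of this t-structure, and define bimodules $K_a$ by triangles
\[\tau^{\le a-1}A\to\tau^{\le a}A\to K_a\to\Sigma\tau^{\le a-1}A.\]
The functor $M\mapsto M_A$ commutes with truncation and detects zero objects. As $(\cX,\cY)$ is bounded, we have $\tau^{\le a}A=0$ for $a\ll0$ and $\tau^{\le a}A\cong A$ for $a\gg0$. Moreover,
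\begin{equation}\label{Ka}
(K_a)_A\in\Sigma^{-a}\cH.
\end{equation}
In particular, each $K_a$ is right perfect.

\begin{lemma}\label{triangle}
There is a triangle $L\to A\to Z\to\Sigma L$ in $\D(\Ae)$ such that
\begin{enumerate}
\item $L$ is a finite iterated extension of objects $K_a^\vee\Lo K_b$ with $b\le a$, and
\item $Z$ is a finite iterated extension of objects $K_a^\vee\Lo K_b$ with $b>a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a semi-free bimodule resolution $G_a$ of each $K_a$, with $G_a=0$ if $K_a=0$. Starting from $P_a=0$ for $a\ll0$, represent $\tau^{\le a}A$ by the mapping cone $P_a$ of a chain map $\Sigma^{-1}G_a\to P_{a-1}$. For $a\gg0$ we obtain a semi-free resolution $P=P_a$ of $A$. As a graded bimodule, $P$ is the finite direct sum of the $G_a$, and its differential maps $G_b$ into $\bigoplus_{b'\le b}G_{b'}$.

Since $k$ is a field, semi-free bimodules are K-projective on either side. Hence the dg bimodule
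\[W:=\Hom_A(P,A)\otimes_AP\]
represents $A^\vee\Lo A\cong A$. Likewise $W_{a,b}:=\Hom_A(G_a,A)\otimes_AG_b$ represents $K_a^\vee\Lo K_b$. As a graded bimodule, $W=\bigoplus_{a,b}W_{a,b}$. The differential of $W$ does not decrease $a$ and does not increase $b$. Thus
\[F_r:=\bigoplus_{b-a\le r}W_{a,b}\]
is a dg subbimodule of $W$, and $F_r/F_{r-1}=\bigoplus_{b-a=r}W_{a,b}$ as dg bimodules. We take $L:=F_0$ and $Z:=W/F_0$.
\end{proof}

We can now prove Theorem \ref{intro-cotilt}, together with its twisted version.

\begin{theorem}\label{main-cotilt}
Assume that $Y\Lo U\in\cY$ for all $Y\in\cY$, which is automatic if $A$ is Calabi--Yau. Then $(\cU,\cV)$ is a cotilting t-structure, and the realization functor $\D^\bd(\cH)\to\per A$ is an equivalence.
\end{theorem}

\begin{proof}
Let $b>a$. By \eqref{right-exact} and \eqref{Ka} we have $U\Lo K_a\in\cU_{\mathrm e}^{\le a}$, and by assumption $K_b\Lo U\in\cV_{\mathrm e}^{\ge b}$. Proposition \ref{duality} and Lemma \ref{bimodule-t} therefore give
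\[\Hom_{\D(\Ae)}(A,K_a^\vee\Lo K_b)\cong\Hom_{\D(\Ae)}(U\Lo K_a,K_b\Lo U)=0.\]
Consequently the morphism $A\to Z$ in Lemma \ref{triangle} is zero, and $A$ is a direct summand of $L$ in $\D(\Ae)$.

Let $E$ be an injective object in the heart of $(\cU,\cV)$. Then $C_E$ is a direct summand of $C_E\Lo L$. By \eqref{tensor-hom}, the latter is a finite iterated extension of the objects
\[\RHom_A(K_a,C_E)\Lo K_b\qquad(b\le a).\]
By \eqref{CE} and \eqref{Ka}, the cohomology of $\RHom_A(K_a,C_E)$ is concentrated in degree $-a$. Hence \eqref{right-exact} shows that the displayed object lies in $\cU^{\le b-a}\subseteq\cU$. It follows that $C_E\in\cU$, so $C_E$ belongs to the heart.

The t-structure $(\cU,\cV)$ is non-degenerate by Lemma \ref{smooth}(3), so it is cotilting by \S\ref{t-str}. The last assertion follows from Lemma \ref{efface}.
\end{proof}

\begin{remark}
Let $A$ be a smooth commutative domain of finite type over $k$. Then $U$ is a line bundle, and so a direct summand of a finite sum of copies of $A$ as a bimodule. The assumption of Theorem \ref{main-cotilt} therefore holds for every t-structure. For these rings we recover the theorem of Pavon and Vit\'oria without classifying t-structures. In particular, we recover the cotilting property of the t-structure attached to a codimension function in \cite{HNS24}.
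\end{remark}

\begin{example}\label{cycle}
The assumption on $U$ cannot be dropped. Let $A$ be the path algebra of the oriented cycle with two vertices. It is noetherian and twisted Calabi--Yau of dimension one. Let $P_1$ and $P_2$ be the indecomposable summands of $A$, and let $S$ be the simple cokernel of the arrow $P_1\to P_2$. Then
\[\RHom_A(P_1,S)=0,\qquad\RHom_A(S,S)\cong k,\qquad\RHom_A(S,P_1)\cong\Sigma^{-1}k.\]
Thus $T:=P_1\oplus\Sigma^{-2}S$ generates $\per A$, and $B:=\RHom_A(T,T)$ is a smooth connective dg algebra. Its only nonzero cohomology groups are $H^0(B)\cong k[t]\times k$ and $H^{-1}(B)\cong k$. By Lemma \ref{smooth}(2), the standard t-structure of $B$ gives a bounded t-structure in $\per B\simeq\per A$. Its heart is $\fmod(k[t]\times k)$. The realization functor is not full, since $\Sigma^{-2}S$ and $P_1$ lie in different blocks of $\fmod(k[t]\times k)$ after taking cohomology, while $\per A$ is indecomposable.
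\end{example}

\section{Silting complexes and nilpotent ideals}\label{sec-ideals}

In this section we prove Theorem \ref{intro-prime}. Its first part is Theorem \ref{main-cotilt} for the standard t-structure.

\begin{theorem}\label{discrete}
Let $A$ be a connective twisted Calabi--Yau dg algebra such that $\bigoplus_iH^i(A)$ is a noetherian right $H^0(A)$-module. Then $H^i(A)=0$ for all $i\ne0$.
\end{theorem}

\begin{proof}
By Lemma \ref{smooth}(2), the standard t-structure of $\D(A)$ restricts to a bounded t-structure in $\per A$. It is the lift of this restriction, and it is preserved by $-\Lo U$. The dg module $\Hom_k(A,k)$ represents the functor $\Hom_k(H^0(-),k)$. It is therefore the object $C_E$ for the injective $H^0(A)$-module $E=\Hom_k(H^0(A),k)$. By Theorem \ref{main-cotilt}, its cohomology is concentrated in degree zero, and hence so is that of $A$.
\end{proof}

Recall that $T\in\per A$ is a \emph{compact silting object} if it generates $\per A$ as a thick subcategory and $\Hom(T,\Sigma^iT)=0$ for $i>0$. It is \emph{tilting} if this also holds for $i<0$. The two notions are known to agree over finite-dimensional symmetric algebras \cite{AI12}.

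\begin{corollary}\label{silt-tilt}
Let $A$ be a Calabi--Yau dg algebra and $T$ a compact silting object. If $\bigoplus_i\Hom_{\D(A)}(T,\Sigma^iT)$ is a noetherian right $\End_{\D(A)}(T)$-module, then $T$ is tilting.
\end{corollary}

\begin{proof}
Smoothness and the Calabi--Yau property are invariant under derived Morita equivalence; see \cite[\S3]{Kel11}. So Theorem \ref{discrete} applies to $\RHom_A(T,T)$.
\end{proof}

The finiteness condition is automatic if $A$ is an algebra which is finitely generated as a module over a noetherian central subring.

For the rest of the section, $A$ is a twisted Calabi--Yau \emph{algebra}, so that $U$ is an invertible bimodule. We now apply Proposition \ref{duality} to the filtration of $A$ by a two-sided ideal $I$. Call $I$ \emph{stable} if $UI\subseteq IU$. When $A$ is Calabi--Yau, every ideal is stable.

Fix an injective resolution of the bimodule $A$,
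\[0\to A\to J^0\xrightarrow{d}J^1\to\cdots,\]
and regard $A$ as the kernel of $d$ in $J^0$. Since $\Ae$ is free over $A$, each $J^i$ is injective as a right $A$-module. Hence $I^\vee$ is represented by the complex of bimodules $\Hom_A(I,J)$.

\begin{proposition}\label{dual-basis}
Let $I$ be a stable ideal of $A$ which is right perfect. Then there are $x_1,\dots,x_r\in I$ and $\varphi_1,\dots,\varphi_r\in\Hom_A(I,J^0)$ such that
\begin{enumerate}
\item $\sum_i\varphi_i(x_iy)=y$ for all $y\in I$, and
\item $\sum_id\varphi_i\otimes x_i=0$ in $\Hom_A(I,J^1)\otimes_AI$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\iota\colon I\to A$ and $\pi\colon A\to A/I$ be the canonical maps. Since $U$ is flat on both sides, we have $U\Lo I\cong UI$ and $(A/I)\Lo U\cong U/IU$. The naturality in Proposition \ref{duality} gives a commutative square
\[\begin{tikzcd}
\Hom_{\D(\Ae)}(A,A^\vee\Lo A)\ar[r,"\sim"]\ar[d,"\iota^\vee\otimes\pi"']&\Hom_{\Ae}(U,U)\ar[d]\\
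\Hom_{\D(\Ae)}(A,I^\vee\Lo A/I)\ar[r,"\sim"]&\Hom_{\Ae}(UI,U/IU).
\end{tikzcd}\]
Every bimodule endomorphism of $U$ maps $UI$ into $UI\subseteq IU$. So the right vertical map is zero, and hence so is the left one. Applying this to the canonical isomorphism $A\cong A^\vee\Lo A$, we see that the composite
\[A\xrightarrow{\iota^\vee}I^\vee\to I^\vee\Lo A/I\]
vanishes. On $H^0$, the first map sends $1$ to $\iota\in\Hom_A(I,A)=H^0(I^\vee)$. By the long exact cohomology sequence, $\iota$ lies in the image of $H^0(I^\vee\Lo I)\to H^0(I^\vee)$.

The morphism $I^\vee\Lo I\to I^\vee$ factors through the ordinary tensor product, that is, through the chain map
\[\Hom_A(I,J)\otimes_AI\to\Hom_A(I,J),\qquad\varphi\otimes x\mapsto\bigl(y\mapsto\varphi(xy)\bigr).\]
Both of these complexes vanish in negative degrees. Thus some cocycle $\sum_i\varphi_i\otimes x_i$ of degree zero is mapped to $\iota$ itself. This is (1), and the cocycle condition is (2).
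\end{proof}

\begin{corollary}\label{left-unit}
In the situation of Proposition \ref{dual-basis}, put $z:=\sum_i\varphi_i(x_i)$. Then the following hold:
\begin{enumerate}
\item $\sum_i\varphi_i(\rho(x_i))\in A$ for every endomorphism $\rho$ of the left $A$-module $I$. In particular, $z\in A$.
\item $zy=y$ for all $y\in I$.
\item $zb=0$ for all $b\in A$ with $Ib=0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The rule $\psi\otimes x\mapsto\psi(\rho(x))$ defines a map $\Hom_A(I,J^1)\otimes_AI\to J^1$. Applying it to Proposition \ref{dual-basis}(2), we find that $d$ annihilates $\sum_i\varphi_i(\rho(x_i))$. This proves (1). The maps $\varphi_i$ are right $A$-linear, so $zb=\sum_i\varphi_i(x_ib)$ for all $b\in A$. This gives (3) directly, and it gives (2) by Proposition \ref{dual-basis}(1).
\end{proof}

We recall some facts from Goldie theory; see \cite[Chapters 6, 7, and 10]{GW04}. A semiprime right noetherian ring $A$ has a semisimple classical right quotient ring $Q$. The left $A$-module $Q$ is flat, we have $Q\otimes_AQ\cong Q$, and every right ideal $I'$ of $Q$ satisfies $I'=(A\cap I')Q$. The right $Q$-modules are exactly the nonsingular injective right $A$-modules. Finally, a right order in a simple artinian ring is prime.

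\begin{theorem}\label{prime}
A right noetherian twisted Calabi--Yau algebra $A$ is a finite direct product of prime rings.
\end{theorem}

\begin{proof}
By Lemma \ref{smooth}(2), every ideal of $A$ is right perfect.

We first show that $A$ is semiprime. Let $N$ be the largest nilpotent ideal of $A$. Since $U$ is invertible, the rule $UI=\sigma(I)U$ defines a permutation $\sigma$ of the ideals of $A$ which preserves inclusions and products. Thus $\sigma(N)=N$, so $N$ is stable. Let $z$ be the element that Corollary \ref{left-unit} attaches to $N$. If $N\ne0$, choose a nonzero element $y$ in the last nonzero power of $N$. Then $y\in N$ and $Ny=0$, so that $y=zy=0$. This contradiction shows that $N=0$.

Let $Q=Q_1\times\dots\times Q_s$ be the quotient ring of $A$, where the $Q_i=e_iQ$ are simple artinian and the $e_i$ are central idempotents. We next show that the ideal $I_i:=A\cap(1-e_i)Q$ is stable. Since $A$ is smooth and $Q\Lo Q\cong Q$, we have
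\[Q_i\Lo A^!\Lo Q_j\cong\RHom_{\Ae}(A,Q_j\otimes Q_i)\cong\RHom_{Q^{\mathrm e}}(Q,Q_j\otimes Q_i).\]
If $i\neq j$, the central idempotent $e_j\otimes e_i$ of $Q^{\mathrm e}$ acts as zero on $Q$ and as the identity on $Q_j\otimes Q_i$. The last complex is then acyclic, and therefore
\begin{equation}\label{blocks}
Q_i\otimes_AU\otimes_AQ_j=0\qquad(i\ne j).
\end{equation}
The autoequivalence $-\otimes_AU$ of $\Mod A$ preserves nonsingular injective modules, so $Q_i\otimes_AU$ is a right $Q$-module. By \eqref{blocks} it is a right $Q_i$-module, and hence it is annihilated by $I_i$. The embedding $A/I_i\subseteq Q_i$ induces an embedding $U/I_iU\subseteq Q_i\otimes_AU$. It follows that $UI_i\subseteq I_iU$, as claimed.

Now let $z\in A$ be the element that Corollary \ref{left-unit} attaches to $I_i$. We have $(1-z)I_i=0$ and $I_iQ=(1-e_i)Q$, so $(1-z)(1-e_i)=0$. Since $I_i(A\cap e_iQ)=0$, we also have $z(A\cap e_iQ)=0$, and so $ze_i=0$. Together these give $z=1-e_i$. Thus every $e_i$ belongs to $A$, and $A=\prod_ie_iA$. Each factor $e_iA$ is a right order in $Q_i$, and is therefore prime.
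\end{proof}

Theorems \ref{discrete} and \ref{prime} together prove Theorem \ref{intro-prime}. Corollary \ref{left-unit} also yields a noncommutative form of the normality of regular rings. Stafford \cite{Sta94} proved a result of this kind for Auslander-regular Cohen--Macaulay algebras whose finitely generated projective modules are stably free.

\begin{theorem}\label{max-order}
A prime Calabi--Yau algebra $A$ which is left and right noetherian is a maximal order in its quotient ring $Q$.
\end{theorem}

\begin{proof}
By \cite[Proposition 5.1.4]{MR01}, we must show that $q\in Q$ lies in $A$ whenever $Iq\subseteq I$ or $qI\subseteq I$ for some nonzero ideal $I$. As $A^\op$ is also Calabi--Yau, it suffices to treat the case $Iq\subseteq I$.

Take $x_i$, $\varphi_i$, and $z$ as in Corollary \ref{left-unit}. Since $(1-z)I=0$ and $A$ is prime, we have $z=1$. Right multiplication by $q$ is an endomorphism of the left $A$-module $I$, so $w:=\sum_i\varphi_i(x_iq)$ belongs to $A$. Choose a regular element $c\in A$ with $qc\in A$. Then
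\[wc=\sum_i\varphi_i(x_iqc)=z\cdot qc=qc,\]
and hence $q=w\in A$.
\end{proof}

\begin{remark}
Theorem \ref{max-order} does not extend to all twisted Calabi--Yau algebras: the algebra in Example \ref{cycle} is a hereditary order which is not maximal. Smoothness alone does not suffice for Theorem \ref{prime}, as triangular matrix algebras show.
\end{remark}

\section{Artin--Schelter regular algebras}\label{sec-AS}

A graded algebra $A=k\oplus A_1\oplus A_2\oplus\cdots$ with finite-dimensional components is \emph{Artin--Schelter regular} if it has finite global dimension $n$ and, on both sides, $\Ext^i_A(k,A)$ vanishes for $i\ne n$ and is one-dimensional for $i=n$. We impose no growth condition. The grading here is an internal one, so $A$ is an algebra in the sense of our convention. Every Artin--Schelter regular algebra is twisted Calabi--Yau by \cite[Lemma 1.2]{RRZ14}.

The step from semiprime rings to domains is a classical rank argument, which goes back to Walker \cite{Wal72}.

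\begin{theorem}\label{domain}
A right noetherian Artin--Schelter regular algebra $A$ is a domain.
\end{theorem}

\begin{proof}
By Theorem \ref{prime}, $A$ is semiprime. Let $Q$ be its semisimple right quotient ring. For a finitely generated $A$-module $M$, let $\ell(M)$ be the length of the $Q$-module $M\otimes_AQ$. The function $\ell$ is additive on exact sequences and positive on nonzero right ideals. Every finitely generated graded module has a finite resolution by free modules of finite rank. For such a module $M$, the integer $\ell(M)$ is therefore a multiple of $\ell(A)$.

Let $a\in A$ be a nonzero homogeneous element. Then $0<\ell(aA)\le\ell(A)$, so $\ell(aA)=\ell(A)$. Hence $\ell$ vanishes on the right annihilator of $a$, and this annihilator must be zero. Thus products of nonzero homogeneous elements are nonzero. Comparing terms of top degree, we conclude that $A$ is a domain.
\end{proof}

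Artin--Schelter regularity is defined for a Hopf algebra by the same homological conditions, with $k$ the trivial module. A noetherian Artin--Schelter regular Hopf algebra with bijective antipode is twisted Calabi--Yau; see \cite{BZ08} and \cite[Lemma 1.3]{RRZ14}. Theorem \ref{prime} thus gives the following result, which Brown and Goodearl \cite{BG97} proved in the presence of a polynomial identity.

\begin{corollary}
A noetherian Artin--Schelter regular Hopf algebra with bijective antipode is a finite direct product of prime rings.
\end{corollary}

Our arguments say nothing about the Auslander condition or the Gelfand--Kirillov dimension of these algebras. They also depend on the right perfectness of the filtration, which enters through \eqref{tensor-hom}. We do not know whether any finiteness condition is really necessary.

\begin{question}
Let $A$ be a connective Calabi--Yau dg algebra.
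\begin{enumerate}
\item If $H^i(A)=0$ for $i\ll0$, is the cohomology of $A$ concentrated in degree zero?
\item If $A$ is an algebra, not necessarily noetherian, is it semiprime?
\end{enumerate}
\end{question}

A positive answer to (1) would show that every compact silting object over a Calabi--Yau algebra is tilting.

\end{document}
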